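\documentclass{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb}
\usepackage{mathrsfs}
\usepackage[hmargin=3cm, vmargin=3cm]{geometry}
\usepackage[breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathscr{O}}
\newcommand\A{\mathscr{A}}
\newcommand\G{\mathscr{G}}
\newcommand\I{\mathscr{I}}
\newcommand\Q{\mathscr{Q}}
\newcommand\db{\bar\partial}
\newcommand\pr{\noindent\textit{Proof} : }
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\dv{div}

\begin{document}
\title{Families of non-hyperelliptic curves with torsion Ceresa class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of non-hyperelliptic curves of genus $g\geq 4$ with torsion Ceresa class has at most two moduli, and at most one if $g\geq 6$. The bound two is attained in genus 5.
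\end{abstract}
\maketitle

\section{Introduction}
Let $J$ be the Jacobian of a smooth complex projective curve $C$ of genus $g\geq 3$. A divisor class $e$ of degree 1 defines an embedding $x\mapsto [x]-e$ of $C$ in $J$. The cycle $[C]-[(-1_J)^*C]$ is homologous to zero, and its Abel-Jacobi invariant is the \emph{Ceresa class} $\mathfrak{c}_e(C)$. We say that $C$ has \emph{torsion Ceresa class} if $\mathfrak{c}_e(C)$ is torsion for some $e$.

Hyperelliptic curves have this property, and a very general curve does not \cite{C}. Beauville found a plane quartic with torsion Ceresa class \cite{B}; see also \cite{BS, BLLS}. His curve turned out to lie in a one-parameter family of such quartics \cite{LS}, and there are one-parameter families in genus 4 and 5 as well \cite{QZ}. Families with two moduli were then found by Laterveer in genus 5 \cite{L} and by Deng in genus 3 \cite{D}.

How far can this go? The positive-dimensional families are not Zariski dense in $\mathscr{M}_g$ \cite{GZ, Ha, KT}. Extending the work of Collino and Pirola in genus 3 \cite{CP}, Pirola and Zucconi proved that the non-hyperelliptic ones have dimension at most $2g-2$ \cite{PZ}.

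We show here that for $g\geq 4$ the true maximum is 2, and that it is never reached for $g\geq 6$. The proof is local. The first derivative of the Ceresa class produces a quadratic form of rank at most 6 on a space of dimension $g+1$ attached to a two-parameter family. For $g\geq 6$ this form is degenerate, which forces the family to come from a pencil of degree 4; a second order argument excludes that case. Trigonal curves and plane quintics, the exceptions to Petri's theorem, need a separate treatment.

We do not decide whether Laterveer's family is the only one with two moduli in genus 4 or 5, nor whether one-parameter families exist for some $g\geq 6$.

\bigskip
\section{The result}
\begin{thm}
Let $g\geq 4$, and let $\mathscr{Z}\subset\mathscr{M}_g$ be a subvariety consisting of non-hyperelliptic curves with torsion Ceresa class. Then $\dim\mathscr{Z}\leq 2$. If $g\geq 6$, then $\dim \mathscr{Z}\leq 1$.
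\end{thm}

The first bound is attained by the Humbert curves $\sum x_i^2=\sum a_ix_i^2=\sum a_i^2x_i^2=0$ in $\P^4$ \cite{L}, which have two moduli. This can be seen by the method of \cite{B}. The sign changes $x_i\mapsto \varepsilon_ix_i$ act on $H^1(C,\C)$ through the characters $\prod_{j\neq i}\varepsilon_j$, and no product of three of these is trivial. So they have finitely many common fixed points on the intermediate Jacobian, and if $8e$ is canonical they fix a multiple of $\mathfrak{c}_e(C)$.

The rest of the paper is the proof of the Theorem. We fix a family $\mathscr{C}=(C_t)_{t\in S}$ of non-hyperelliptic curves of genus $g\geq 4$ with torsion Ceresa class, over a ball $S\subset\C^n$, with everywhere injective Kodaira-Spencer map. We must exclude $n=3$ for $g=4,5$, and $n=2$ for $g\geq 6$.

We write line bundles additively. Put $C=C_0$, $K=K_C$, $V=H^0(K)$, and let $I_2\subset\Sym^2V$ be the space of quadrics containing the canonical curve. Let $\Xi\subset H^1(-K)$ be the tangent space to $S$ at $0$, with its basis $\xi_k=\partial/\partial t_k$. Each $\xi\in\Xi$ defines a symmetric map $V\to H^1(\O_C)=V^*$, with kernel $\ker\xi$. We use freely the theorems of Clifford, Castelnuovo, Noether and Petri \cite[Ch.~III]{ACGH}.

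\bigskip
\section{Derivatives of the Ceresa class}
We start with a reformulation of Harris' harmonic volume \cite{H}. Trivialize the family differentiably. Let $\mathscr{P}$ be the space of smooth complex functions on the universal cover of $C$ whose differential descends to $C$. The Abel-Jacobi map of $C_t$ gives a section $p_t:H^1(C,\C)\to\mathscr{P}$ such that the forms $dp_t(x)$ are harmonic on $C_t$. Changing $e$ adds to $p_t$ an arbitrary real linear form. By Stokes' formula there is a unique alternating trilinear form $\Lambda$ on $\mathscr{P}$ which is zero on the image of $p_0$ and satisfies
\[\Lambda(F,u,v)=\int_C F\,du\wedge dv\qquad\text{for } F\in \mathscr{C}^\infty(C).\]

View the Ceresa classes in $\operatorname{Hom}(\bigwedge^3H^1(C,\Z),\R/\Z)$. Integration along the linear homotopy from $p_0$ to $p_t$ shows that the classes of $C_t$ and $C$ differ by $2p_t^*\Lambda$. Adding a linear form $v$ to $p_t$ adds $v\wedge(\text{cup product})$ to $p_t^*\Lambda$. Modulo such terms $p_t^*\Lambda$ is continuous in $t$ and takes countably many values, so it is zero. We can therefore choose $p_t$, smooth in $t$, with $p_t^*\Lambda=0$.

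Extend each $\alpha\in V$ to a holomorphic family $\alpha_t\in H^0(K_{C_t})$, and put $\hat\alpha_t=p_t[\alpha_t]$. Since $\alpha_t\wedge\beta_t=0$, we have
\begin{equation}\label{basic}
\Lambda(\hat\alpha_t,\hat\beta_t,u)=0\qquad\text{for all } t\in S,\ u\in\mathscr{P}.
\end{equation}
Let $\partial_k$ denote $\partial/\partial t_k$ at $0$. The $(0,1)$-part of $\partial_k\alpha$ is $\mu_k\alpha$, where $\mu_k$ is a Dolbeault representative of $\xi_k$; all representatives arise from a suitable trivialization. Put
\[V'=\Bigl\{w=(\alpha_1,\dots,\alpha_n)\in V\otimes\Xi\ \Bigm|\ \sum\xi_k\alpha_k=0\Bigr\}.\]
For $w\in V'$ we can choose the extensions so that $\sum\partial_k\alpha_k$ is exact. Then $F_w:=\sum\partial_k\hat\alpha_k$ is a function on $C$, which depends linearly on $w$, and $\db F_w=\sum\mu_k\alpha_k$.

\begin{lem}\label{cubic}
There are linear forms $\Psi_{kl}=-\Psi_{lk}$ on $\Sym^3V$ such that
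$\int_CF_w\mu_k\beta\gamma=\sum_l\Psi_{kl}(\alpha_l\beta\gamma)$ for all $w\in V'$ and $\beta,\gamma\in V$.
\end{lem}
\pr Put $\Psi_{kl}(\alpha,\beta,\gamma)=\Lambda(\partial_l\hat\alpha,\partial_k\hat\beta,\hat\gamma)$. By \eqref{basic} this does not depend on the extensions, and the formula holds. The derivative of \eqref{basic} shows that $\Psi_{kl}$ is symmetric in $\beta,\gamma$, and clearly $\Psi_{kl}(\alpha,\beta,\gamma)=-\Psi_{lk}(\beta,\alpha,\gamma)$. Applying these two rules alternately three times gives $\Psi_{kl}=-\Psi_{lk}$, hence $\Psi_{kl}$ is symmetric.\qed

\smallskip
Let $\xi\in\Xi$ be represented by $\mu$, let $\alpha\in\ker\xi$, and write $F_\alpha$ for $F_{\alpha\otimes\xi}$. By the Lemma and Noether's theorem, $F_\alpha\mu=\db y_\alpha$ for a smooth section $y_\alpha$ of $-K$. Therefore
\begin{equation}\label{square}
F_\alpha^2-2y_\alpha\alpha=\kappa^2\qquad\text{for some }\kappa\in\C .
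\end{equation}

\begin{lem}\label{corank}
For $\xi\neq 0$ in $\Xi$ we have $\dim\ker\xi\leq 1$.
\end{lem}
\pr Assume $\dim\ker\xi\geq 2$. For $\alpha,\beta\in\ker\xi$ consider $F_\alpha\beta-F_\beta\alpha$, the adjoint form of \cite{CP}. By the derivative of \eqref{basic} it is orthogonal to all closed forms; being of type $(1,0)$, it vanishes. So $v=F_\alpha/\alpha$ is independent of $\alpha$. As $\db v=\mu$, locally $v$ is the sum of a smooth and a meromorphic vector field. Let $Z$ be its polar divisor. Then $Z\neq 0$ and $\ker\xi=H^0(K-Z)$.

A general $\alpha\in\ker\xi$ has a zero outside $Z$, so $\kappa=0$ in \eqref{square}, and $v^2\alpha=2y_\alpha$ is smooth. Thus $H^0(K-2Z)=H^0(K-Z)$. Riemann-Roch gives $h^0(2Z)\geq\deg Z+1$, which contradicts Clifford's theorem.\qed

\begin{lem}\label{span}
Let $n\geq 2$. The elements of $\Xi$ have no common kernel, so that $\dim V'=(n-1)g$. The components $\alpha_k$ of the elements of $V'$ span $V$, and the $\Psi_{kl}$ vanish on $V\cdot I_2$.
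\end{lem}
\pr We may assume $n=2$. If $\alpha\neq 0$ is in the common kernel, some $\xi\neq0$ is degenerate on $V/\C\alpha$, against Lemma \ref{corank}.

Suppose $V'\subset V_0\otimes\Xi$ for a hyperplane $V_0$. The image of $V_0\otimes\Xi$ in $V^*$ has dimension $g-2$, so some plane $U\subset V$ is orthogonal to $V_0$ for all $\xi$. If $U\not\subset V_0$, then $U\cap V_0$ is a common kernel. If $U\subset V_0$, some $\xi\neq 0$ is degenerate on $V_0/U$; it has corank $\geq 3$ on $V_0$, hence $\geq 2$ on $V$. Both are impossible. The last assertion now follows from Lemma \ref{cubic}.\qed

\smallskip
The next Lemma uses the second derivative.

\begin{lem}\label{residue}
Assume $\kappa\neq0$ in \eqref{square}, and let $D$ be the part of $\dv\alpha$ where $F_\alpha=\kappa$. For all $\beta,\gamma\in V$, the sum $\Res_D$ of the residues of $\frac\beta\alpha\,d\bigl(\frac\gamma\alpha\bigr)$ at the points of $D$ is zero.
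\end{lem}
\pr Denote by a prime the derivative in the direction $\xi$, and write $F,y$ for $F_\alpha,y_\alpha$. Differentiate \eqref{basic} twice and take $u=\hat\gamma'$. Using also the first derivative of \eqref{basic}, we get
\[2\Lambda(\hat\alpha',\hat\beta',\hat\gamma')=\Lambda(\hat\beta'',\hat\gamma,\hat\alpha')-\Lambda(\hat\alpha'',\hat\beta,\hat\gamma').\]
The sum over cyclic permutations gives $\Lambda(\hat\alpha',\hat\beta',\hat\gamma')=0$, that is, $\int F\beta'\wedge\gamma'=0$.

Write $\beta'=\beta_1+\mu\beta$ and $\gamma'=\gamma_1+\mu\gamma$, so that $\int F\mu(\beta\gamma_1-\gamma\beta_1)=0$. Since $\beta'$ and $\gamma'$ are closed, $\db(\beta\gamma_1-\gamma\beta_1)=\mu\omega$, where $\omega=\beta^2d(\gamma/\beta)\in H^0(3K)$. As $F\mu=\db y$, integration by parts gives $\int y\mu\omega=0$.

Put $G=F^3/6-\kappa^2F/2$. By \eqref{square}, $y\mu=\db(G/\alpha^2)$ outside the zeros of $\alpha$. Near a zero where $F=\pm\kappa$, the function $G\pm\kappa^3/3$ is a smooth multiple of $(F\mp\kappa)^2$, hence of $\alpha^2$. By Stokes' formula, $\omega/\alpha^2$ has the same total residue on $D$ and on $\dv\alpha-D$. These two residues add up to $0$, so both vanish.\qed

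\bigskip
\section{A quadratic form}
Let $\G=K\otimes T_{\mathscr{C}}|_C$; it is the extension $0\to\O_C\to\G\to K\otimes\Xi\to0$ defined by $\Xi$. Its sections are the tuples $(F,\alpha_1,\dots,\alpha_n)$ with $\alpha_k$ holomorphic and $\db F=\sum\mu_k\alpha_k$. Thus $W:=H^0(\G)$ is identified with $\C\oplus V'$, the pair $(c,w)$ corresponding to $F=c+F_w$. We write $1$ for $(1,0)$.

A frame of $\G^*$ at $x\in C$ gives $n+1$ linear forms on $W$ with coefficients in $\O_x$. We call a quadratic form $q$ on $W$ \emph{admissible} if $q(1)=1$ and if, for every $x$, it lies in the ideal generated by these forms. It is enough to check this with smooth coefficients, as one sees by taking the holomorphic part of their Taylor series.

\begin{lem}\label{petri}
If $n\geq 2$ and $C$ is neither trigonal nor a plane quintic, there is an admissible form.
\end{lem}
\pr By Lemma \ref{span} and Petri's theorem, $\Psi_{kl}$ factors through $H^0(3K)$. Represent it by a $(0,1)$-form $\sigma_{kl}=-\sigma_{lk}$ with values in $-2K$. By Lemma \ref{cubic} we can write
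\begin{equation}\label{y}
F_w\mu_k-\sum_l\sigma_{kl}\alpha_l=\db y_k(w).
\end{equation}
Then $M(w)=F_w^2-2\sum y_k(w)\alpha_k$ is holomorphic on $C$, hence constant, and $q=c^2-M(w)=(c+F_w)(c-F_w)+2\sum y_k\alpha_k$ is admissible.\qed

\smallskip
Let $q$ be admissible, with rank $r$ and radical $R$, and let $\rho$ be the rank of the subsheaf of $\G$ generated by $R$. The subspace $W_x$ of sections vanishing at $x$ is totally isotropic. For general $x$ its image in $W/R$ has codimension at most $n+1-\rho$, so
\begin{equation}\label{rank}
\rho+r/2\leq n+1 .
\end{equation}

We say that $\Xi$ is \emph{tetragonal} if there is a line bundle $B$ of degree $g+1$ and a base point free pencil $N=\langle n_1,n_2\rangle\subset H^0(B)$ such that the maps $n_i:\O_C\to B$ extend to $h_i:\G\to B$. Let $\zeta\in H^1(-2B)$ be the pull-back by $n_1/n_2$ of a generator of $H^1(\O_{\P^1}(-2))$. By the Koszul sequence of $N$, the condition means $\Xi\subset\zeta\cdot H^0(2B-K)$. Since $2B-K$ has degree 4, \emph{a tetragonal $\Xi$ has dimension at most $2$}.

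\begin{prop}\label{ranks}
Let $n=2$, $g\geq5$, and let $q$ be an admissible form of rank $r$.

{\rm (a)} If $r\geq5$, then $g=5$.

{\rm (b)} If $r=4$ and $C$ is not trigonal, then $\Xi$ is tetragonal.

{\rm (c)} If $r\leq3$, then $C$ has a trigonal pencil $|A|$; if moreover $g\geq6$, then $K-A$ embeds in $\G$.
\end{prop}
\pr Let $L\subset\G$ be an invertible subsheaf of degree $2g-2-d$ with $h^0(L)\geq2$. The map $L\to K\otimes\Xi$ is given by two sections of $K-L$, which are independent by Lemma \ref{corank}. Hence $d\geq3$, and by Clifford's theorem
\begin{equation}\label{line}
h^0(L)\leq g-1-(d-1)/2 .
\end{equation}
In particular $h^0(L)\leq g-2$, with equality only if $K-L$ is a trigonal pencil.

(a) By \eqref{rank} we have $R=0$ and $g+1=r\leq 6$.

(b) Here $\dim R=g-3$, and by \eqref{rank} $R$ generates $L(-P)$ for a line subbundle $L\subset\G$ and an effective divisor $P$. Identify $(W/R,q,1)$ with $(\mathrm{M}_2(\C),\det,\mathrm{Id})$. For general $x$ the image of $W_x$ is an isotropic plane, which we may assume to be of the form $\{X\,|\,X\cdot{}^t(n_1(x),n_2(x))=0\}$. The resulting map $(n_1:n_2):C\to\P^1$ is not constant, since $h^0(L)<g-1$. Let $B$ be the pull-back of $\O(1)$. Then $W$ generates a subsheaf $B\oplus B$ of $\G/L$, of some colength $\delta$, and $1$ maps to $(n_1,n_2)$.

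We claim that $\deg P\geq\delta$. In a local coordinate $z$, $\G^*$ has a frame $(z^{j}\ell_1,z^{k}\ell_2,\ell)$ with $j\leq k$, where $(\ell_1,\ell_2)$ is a frame of $(B\oplus B)^*$. We have $q=\ell_1\ell_1'+\ell_2\ell_2'$ for a basis $(\ell_1,\ell_2,\ell'_1,\ell'_2)$ of $(W/R)^*\otimes\O_x$. As $q$ is irreducible, $j=0$. Modulo $\ell_1$, admissibility reads $\ell_2(\ell_2'-z^ku)=\ell u'$ for some linear forms $u,u'$. Since $\ell$ does not vanish on $R$, for $k>0$ it is a unit times $\ell'_2-z^ku$ modulo $\ell_1$. So $\ell|_R$ is divisible by $z^k$, which proves the claim.

Put $\deg L=2g-2-d$. Applying \eqref{line} to $L(-P)$ gives $d+\delta\leq5$, and $2g-2+d=2\deg B+\delta$ shows that $d+\delta$ is even. As $d\geq4$, we get $d=4$, $\delta=0$ and $\deg B=g+1$.

(c) If $r=3$, then $\rho=1$ and $\dim R=g-2$, so \eqref{line} applies. Let $r\leq2$. Write $q=\ell\ell'$ with $\ell(1)=\ell'(1)=1$ and $W_x\subset\ker\ell$ for general $x$. The subbundle $\mathscr{F}\subset\G$ generically generated by $\ker\ell$ does not contain $1$, and has rank 2 by \eqref{line}. Let $Z$ be the zero divisor of $1$ in $\G/\mathscr{F}$. Then $\mathscr{F}$ embeds in $K\otimes\Xi$ with colength $\deg Z$, and $h^0(\mathscr{F})=g$, so $\deg Z\geq g$.

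At a point of multiplicity $k>0$ in $Z$, take a frame $(z^k\ell,\ell+a_1,a_2)$ of $\G^*$ with $a_i(1)=0$. The forms $\alpha_1,\alpha_2$ generate the same module as $z^ka_1,a_2$, so $a_2$ is nonzero modulo $z$ by Lemma \ref{span}. Put $\lambda=\ell'-\ell$. Modulo $\ell+a_1$ and $a_2$, admissibility reads $a_1(a_1-\lambda-z^ku)=0$ for some $u$; this holds in a domain, in which $a_1\neq 0$. Hence $a_1\equiv\lambda$ modulo $(z^k,a_2)$.

Let $R'$ be a hyperplane of $\ker\ell$ on which $\lambda=0$. We have just seen that the image of $\bigwedge^2R'$ in $H^0(\det\mathscr{F})$ vanishes on $Z$. So $R'$ generates a sheaf $\mathscr{F}'$, of rank 2 by \eqref{line}, with $\deg\mathscr{F}'\leq 4g-4-2\deg Z\leq2g-4$. In particular $h^0(\det\mathscr{F}')\leq g-2$. We now argue as in \cite{PR}. The cone of decomposable vectors in $\bigwedge^2R'$ has dimension $2g-5>g-2$, so $\mathscr{F}'$ has a line subbundle $L$ with $h^0(L)\geq2$. If $h^0(L)=g-2$ we are done.

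Otherwise $L'=\mathscr{F}'/L$ also has two sections, both degrees are at most $2g-7$, and $h^0(L)+h^0(L')\geq g-1$. By Clifford's theorem, each of $L,L'$ defines a base point free $g^i_{2i+1}$, and the degrees add up to $2g-4$. For $i\geq2$ such a series is birational, and Castelnuovo's bound leaves only $i=2$, $g=6$. Then $C$ is a smooth plane quintic and the other series is a $g^1_3$, which is impossible. So both series are trigonal pencils, and $g=5$.\qed

\begin{prop}\label{five}
If $g=5$ and $C$ is not trigonal, then $n\neq 3$.
\end{prop}
\pr Let $n=3$, and let $q$ be given by Lemma \ref{petri}; here $\dim W=11$. If $r\geq5$, \eqref{rank} gives $\rho=1$ and $\dim R\geq5$. Then $R$ generates a line bundle with 5 sections which maps nontrivially to $K\otimes\Xi$, so some $\xi\neq0$ kills $V$. This is absurd, hence $r\leq4$.

For each plane $\Xi'\subset\Xi$, the form $q$ restricts to an admissible form, which has rank 4 by Proposition \ref{ranks}(c). The pair $(B,N)$ constructed in (b) is determined by the images of the $W_x$ in $W/R$, so it does not depend on $\Xi'$. Thus $\Xi$ is tetragonal, a contradiction.\qed

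\bigskip
\section{Plane quintics}
\begin{prop}\label{quintic}
If $n=2$ and $C$ is a plane quintic $\Phi=0$, there is an admissible form.
\end{prop}
\pr Identify $V$ with $H^0(\O_{\P^2}(2))$. Let $\Q$ be the cokernel of $(\alpha_1,\alpha_2):\O_{\P^2}(-2)^2\to V'^*\otimes\O_{\P^2}$. A pencil of symmetric matrices of constant corank 1 has odd size, so we may assume that $\xi_2$ is invertible. By Lemma \ref{corank}, $\xi_2^{-1}\xi_1$ has one Jordan block for each eigenvalue, so its scheme of eigenvectors is finite and curvilinear. The degeneracy scheme of $(\alpha_1,\alpha_2)$ is the trace on the Veronese surface of the corresponding scheme in $\P^5$. Therefore $\Q$ is locally isomorphic to $\O^3\oplus\mathfrak{a}$, where $\mathfrak{a}=(z_1,z_2^k)$ in suitable coordinates. Note that $\mathfrak{a}$ is integrally closed and that $\Sym^2\Q$ is torsion free.

The functions $F_w$ define a holomorphic section $F$ of $\Q|_C$. We first extend $F^2$ to $\P^2$. By Lemma \ref{span}, $\Psi_{12}$ is a linear form on $H^0(\O_{\P^2}(6))$; represent it by a $(0,2)$-form $\sigma$ with values in $\O(-9)$. For $\alpha,\beta\in V$ we can write
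\[\Phi\sigma\alpha=\db\tau_\alpha\,,\qquad \tau_\alpha\beta-\tau_\beta\alpha=\db m(\alpha,\beta),\]
with $\tau$ linear and $m$ bilinear. If $\sigma$ is suitably normalized, the class of $\tau_\alpha|_C$ in $H^1(-K)$ is $\Psi_{12}(\alpha\,\cdot)$. So $F_w\mu_1-\tau_{\alpha_2}=\db y_1$ and $F_w\mu_2+\tau_{\alpha_1}=\db y_2$ on $C$, and
\[F_w^2-2y_1\alpha_1-2y_2\alpha_2=M_0(w)+2m(\alpha_2,\alpha_1)\]
with $M_0$ constant. Locally on $\P^2$ we have $\Phi\sigma=\db\sigma'$ and $\tau_\alpha=\sigma'\alpha+\db v_\alpha$, so $m(\alpha,\beta)-v_\alpha\beta+v_\beta\alpha$ is holomorphic. Thus the right-hand side defines $M\in H^0(\Sym^2\Q)$ with $M|_C=F^2$. It suffices to lift $M$ to some $M_1\in\Sym^2V'^*$, for then $c^2-M_1$ is admissible.

The bundle $U=\Q^*\subset V'\otimes\O$ has rank 4, degree $-4$ and no sections. A nonzero saturated subsheaf of $U$ has negative degree. If its degree is $-1$, its Pl\"ucker map has linear image, so it is the kernel of a map $\O^{k+1}\to\O(1)$ given by independent linear forms; in particular its rank $k$ is at most 2.

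View $M$ as a quadratic form on $U$, with generic rank $i$ and radical $U_0$; we may assume $i\geq1$. Its discriminant on $U/U_0$ has degree $8+2\deg U_0$ and is divisible by $\Phi^{i-1}$. Hence either $i=1$, or $i=2$ and $\deg U_0=-1$.

If $i=1$, then $\deg U_0\leq-2$, so $M=fu^2$ with $u:U\to\O(-a)$, $a\leq2$ and $\deg f=2a$. The form $f$ is a square on $C$, hence on $\P^2$. So $M$ is the square of a section of $\Q^{**}$. Since $\mathfrak{a}$ is integrally closed, this section lies in $H^0(\Q)=V'^*$, and we are done.

If $i=2$, then $\I=(V'\otimes\O)/U_0$ is isomorphic to $\O(1)\oplus\O^3$. Both $F$ and $M$ come from $\Q'=\I^*/(\alpha_1,\alpha_2)$, which is locally a direct summand of $\Q$. Put $U'=\Q'^*\subset\I$, and for $u\in\Q'$ let $u^\sharp=u\wedge\alpha_1\wedge\alpha_2\in U'(3)\subset\I(3)$. Lift $F^\sharp$ to $G\in H^0(\P^2,\I(3))$. Then $(\alpha_1(G),\alpha_2(G))=\Phi\varepsilon$ with $\varepsilon\in\C^2$.

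Suppose $\varepsilon=0$. Then $G$ is a section of $U'(3)\cong U'^*$ extending $F$, and $(G^2-M)/\Phi$ is a nonzero section of $(\Sym^2U'^*)(-5)$. As $\deg U'^*=3$, the bundle $U'^*$ is unstable and contains $\O(3)$. Then $U$ has a saturated subsheaf of rank 3 and degree $\geq-1$, which is impossible.

So we may assume $\varepsilon=(0,1)$, after a change of basis in $\Xi$. Locally, lift $F$ to $\tilde F\in\Q'$, write $M=\tilde F^2-\Phi y$ with $y\in\Sym^2\Q'$, and put $e=(G-\tilde F^\sharp)/\Phi$. Then $\alpha_1(e)=0$ and $\alpha_2(e)=1$, so $e$ gives a splitting $\I^*/\alpha_1\cong\Q'\oplus\O$. The formula
\[\tilde M(a+\tau e)=M(a)+2\tau\, y(a,\tilde F^\sharp)-\tau^2\det y\qquad(a\in U',\ \tau\in\O)\]
defines a local lift of $M$ to $\Sym^2(\I^*/\alpha_1)$. Up to sign, $\tilde M$ is the second exterior power of the form $\Phi x^2+2x\tilde F+y$ on $\O\oplus U'$. Replacing $\tilde F$ by $\tilde F+\Phi u$ amounts to the substitution $x\mapsto x+u$, and changes $e$ to $e-u^\sharp$; so it does not change $\tilde M$. Thus $\tilde M$ is a global section. Since $H^1(\I^*(-2))=0$, it lifts to $H^0(\Sym^2\I^*)\subset\Sym^2V'^*$.\qed

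\bigskip
\section{Trigonal curves}
Let $\pi:C\to\P^1$ be of degree 3. Put $A=\pi^*\O(1)$, $\A=\pi_*\O_C$, and let $E$ be the kernel of $\Tr:\pi_*K\to K_{\P^1}$. Recall that $E$ has rank 2 and degree $g-2$, that $H^0(E)=V$, and that $E$ is globally generated, and ample for $g\geq5$. We have $\Sym^2E=\pi_*K^{\otimes 2}$ and $H^0(\Sym^3E)=\Sym^3V/V\cdot I_2$. The trace identifies $\A/\O$ with $E^*\otimes K_{\P^1}$, and $\pi_*T_C$ with $\Sym^2E^*\otimes K_{\P^1}$.

\begin{prop}\label{trigonal}
Assume that $C$ is trigonal, and that $n=3$, or $n=2$ and $g\geq6$. Then $\Xi$ is tetragonal.
\end{prop}
\pr \emph{Step $1$.} By Lemma \ref{span}, $\Psi_{kl}$ is represented by a $(0,1)$-form $\sigma_{kl}=-\sigma_{lk}$ on $\P^1$ with values in $\Sym^3E^*\otimes K_{\P^1}$. We take the $\sigma_{kl}$ and $\mu_k$ supported over a disc without branch points. Define $y_k$ by \eqref{y}, where $\sigma_{kl}\alpha_l$ now means contraction, and put $M=F_w^2-2\sum y_k\alpha_k$. Then $\db M=2\sum(\sigma_{kl}\alpha_l)\alpha_k$ vanishes in $\A/\O$ by skew-symmetry. As $H^0(\A/\O)=0$, \emph{$M$ is a smooth function on $\P^1$}.

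The sheaf $\pi_*\G$ has as a subquotient an extension $0\to\A/\O\to\G'\to E\otimes\Xi\to0$. We have $H^0(\G')=V'$, and $H^1(\G')=0$ by Lemma \ref{span}. So $\G'\cong\I\oplus\O(-1)^m$, where $\I$ is generated by $V'$.

We claim that $F$ and the $y_k$, hence also $M$, factor through $V'\otimes\O\to\I$. Let $(l_1,l_2)$ be a basis of $H^0(A)$, and let $w\in H^0(\I(-1))$. Then $l=l_2F_{l_1w}-l_1F_{l_2w}$ is a holomorphic section of $A$, and
$\db\bigl(l_2y_k(l_1w)-l_1y_k(l_2w)\bigr)=l\mu_k$.
So $l\cdot H^0(K-A)\subset\ker\xi_k$, and $l=0$ by Lemma \ref{corank}. The expression under $\db$ is then a holomorphic section of $A-K$, hence zero. This proves the claim. In particular $w\mapsto(F_w,\alpha_1,\dots,\alpha_n)$ lifts $\I$ to $\pi_*\G$.

Let $\mathfrak{o}=\C[[s]]$ be the completed local ring at a point of $\P^1$. Over $\mathfrak{o}$ we split $\G$ holomorphically, and now write $(F,\alpha_1,\dots,\alpha_n)$ for the coordinates in this splitting, with $F\in\A$. What we have proved gives linear maps $y_k:\I\to\pi_*T_C$ such that
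\begin{equation}\label{local}
F^2\equiv\sum y_k\alpha_k\pmod{\mathfrak{o}}\quad\text{on }\I .
\end{equation}

Let $N=\operatorname{Hom}(\G',\O(-1))$ be the space of equations of $\I$. Restriction to $\A/\O$ gives a map $N\otimes\O(-1)\to E$. It is generically surjective: otherwise \eqref{local} would give a rational function $F\notin\C(\P^1)$ with $F^2\in\C(\P^1)$. It vanishes nowhere: otherwise every element of some fibre of $\A$ would satisfy a quadratic equation, whereas this algebra has a generator. In particular $m\geq2$.

On the other hand, the cup product $\Xi\otimes H^0(K-A)\to H^1(-A)$ has cokernel $H^1(\G'(-1))$, so its rank is $g+2-m$. By Lemma \ref{corank} it kills no nonzero decomposable tensor, so by Hopf's lemma its rank is at least $n+(g-2)-1$. Thus $m\leq5-n$.

\smallskip
\emph{Step $2$: we have $m=2$.} If not, then $m=3$, $n=2$ and $g\geq6$. By Kronecker's classification of pencils, the cup product above is isomorphic to the multiplication of binary forms of degrees $1$ and $g-3$. Its kernel $H^0(\I(-1))$ consists of the pairs $(\alpha_1,\alpha_2)=(x_2f,-x_1f)$ with $\deg f=g-4$. The corresponding $\alpha_1\wedge\alpha_2$ span $\bigwedge^2H^0(E(-1))$, because a skew form which kills them has a Hankel matrix. So their images span $H^0(\O(g-4))$.

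Now $\db M=\eta\,(\alpha_1\wedge\alpha_2)$ for a $(0,1)$-form $\eta$ with values in $\O(2-g)$. Evaluating $M$ on $H^0(\I(-1))$, we see that $\eta$ is orthogonal to $H^0(\O(g-4))$, so $\eta=\db\eta'$. Then $M_1=M-\eta'(\alpha_1\wedge\alpha_2)$ is a holomorphic quadratic form on $\I$, and $c^2-M_1$ is admissible. Since $\I$ is globally generated, of rank 3 and positive degree, $M_1$ has rank $\leq2$.

By Proposition \ref{ranks}(c) and the uniqueness of the trigonal pencil, $K-A$ embeds in $\G$. By the Koszul sequence of $|A|$, this means that $\Xi=\zeta'\cdot H^0(A)$ with $\zeta'\in H^1(-K-A)$. The image of our cup product is then $\zeta'\cdot V$, which has dimension $g$ by Lemma \ref{span}. So $m=2$, a contradiction.

\smallskip
\emph{Step $3$.} We now view $N$ as a pencil in $H^0(K+A)$; let $Z$ be its base divisor. We will show that $\deg Z=g$, and that the elements of $N$ extend to maps $\G\to B:=K+A-Z$.

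By duality, an equation $\nu\in N$ can be written locally as $\Tr\circ\, h_\nu$, where $h_\nu:\G\to K+A$ extends the section $\nu$. The map $h_\nu$ is unique up to adding $\sum\kappa_k(\nu)\alpha_k$, with coefficients $\kappa_k(\nu)$ coming from $\P^1$. For $w\in\I$, $h_\nu(w)$ has trace zero, so $h_\nu(w)=X(w)\nu$ for an endomorphism $X(w)$ of $N$ with meromorphic coefficients. Since $\I\to E\otimes\Xi$ and $N\otimes\O(-1)\to E$ are generically bijective, there is a unique rational choice of $h$ for which $\operatorname{tr}X=0$ on $\I$. It remains to check that this $h$ is regular and vanishes on $Z$.

We work over $\mathfrak{o}$. Choose a basis $(e_1,e_2)$ of $E$ such that $N$ generates $\langle Te_1,e_2\rangle$, where $T$ is a local equation of $\bigwedge^2N\subset H^0(\O(g))$. Lift the dual basis of $\A/\mathfrak{o}$ to $\varphi,\psi\in\A$ with $\varphi\psi\in\mathfrak{o}$, and write $\varphi^2\equiv b\varphi+a\psi$ modulo $\mathfrak{o}$. If $(e_0,e_1,e_2)$ is the basis of $\pi_*K$ dual to $(1,\varphi,\psi)$, then
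\begin{equation}\label{table}
\varphi e_1=e_0+be_1,\qquad\varphi e_2=ae_1,\qquad\psi e_1\in\mathfrak{o}e_2,\qquad\psi e_2\in e_0+\mathfrak{o}e_2 .
\end{equation}
Put $\alpha_k=u_ke_1+v_ke_2$. After a change of the splitting of $\G$, the two equations of $\I$ say that $F=f+x\varphi$ with $f,x\in\mathfrak{o}$, and that
\[H:=Tx+\sum(\delta_ku_k+\varepsilon_kv_k)=0\]
for some $\delta_k,\varepsilon_k\in\mathfrak{o}$. Here $f$ is a linear form in $x,u,v$. The coefficients of $\varphi$ and $\psi$ in \eqref{local} give identities in $\mathfrak{o}[x,u,v]$:
\[x(bx+2f)=\sum(y_k^{11}u_k+y_k^{12}v_k)+H\lambda\,,\qquad ax^2=\sum(y_k^{12}u_k+y_k^{22}v_k)+H\lambda',\]
where $\lambda,\lambda'$ and the $y_k^{ij}$ are linear forms. Compare the coefficients of $x^2$ and $xu_k$ in the second one. We find that $a=Ta'$ with $a'\in\mathfrak{o}$, and that the coefficient of $x$ in $y_k^{12}$ is $-a'\delta_k$ modulo $T$. The coefficients of $x^2$ and $xv_k$ in the first one then give
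\begin{equation}\label{trace}
2f+bx+a'\sum\delta_kv_k\ \in\ \mathfrak{o}H+\sum\mathfrak{o}u_k+\sum\mathfrak{o}Tv_k .
\end{equation}

As $T$ divides $a$, \eqref{table} shows that $\O_Z=\mathfrak{o}/T$, and that $\varphi-b$ and $\psi$ vanish on $Z$. In particular $\deg Z=g$. The local choice
\[h_{Te_1}=TFe_1+\sum\bigl(\delta_k(\varphi-b)+\varepsilon_k\psi\bigr)\alpha_k\,,\qquad h_{e_2}=Fe_2\]
vanishes on $Z$, and by \eqref{table} its $\operatorname{tr}X$ is the left-hand side of \eqref{trace}. Adding $T\alpha_k$ to $h_{Te_1}$ or to $h_{e_2}$ adds $u_k$ or $Tv_k$ to this trace. So by \eqref{trace} we can make the trace zero on $\I$, keeping $h$ regular and zero on $Z$.\qed

\bigskip
\section{End of the proof}
Propositions \ref{five} and \ref{trigonal} exclude $n=3$ for $g=4,5$. Assume from now on that $g\geq6$ and $n=2$. By Lemma \ref{petri} and Propositions \ref{ranks}, \ref{quintic} and \ref{trigonal}, the tangent plane at \emph{every} point of $S$ is tetragonal, so equal to $\zeta\cdot H^0(2B-K)$.

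The data used below ($B$, $N$, and certain points of the curve with their multiplicities) are parameterized by countably many analytic spaces over $S$. By Sard's theorem one of them has a local section. After shrinking $S$ and moving its origin, we may therefore assume that these data vary holomorphically.

\subsection*{First case: $|2B-K|$ has no base point}
We imitate the construction of the connection attached to a 3-web. The maps $h_1,h_2$ are 1-forms on the threefold $\mathscr{C}$ with values in $\mathscr{L}=B-K$. We have $n_2h_1-n_1h_2=a_1dt_1+a_2dt_2$, where $(a_1,a_2)$ is a basis of $H^0(2B-K)$ on each fibre. So $h_1\wedge h_2$ vanishes nowhere, and every 3-form with values in $2\mathscr{L}$ is the product of $h_1\wedge h_2$ with a 1-form on $S$.

The 3-forms $dh_i\wedge h_j+dh_j\wedge h_i$ do not depend on the local trivialization of $\mathscr{L}$ used to compute them. Hence there are 1-forms $\Gamma_{ij}$ on $S$ such that $Dh_i:=dh_i+\sum\Gamma_{ij}\wedge h_j$ satisfies $Dh_i\wedge h_j+Dh_j\wedge h_i=0$ for all $i,j$. This means that $Dh_i=\gamma\wedge h_i$ for a unique local 1-form $\gamma$, independent of $i$. Multiplying the $h_i$ by a unit $u$ changes $\gamma$ to $\gamma+du/u$. So $\mathscr{L}$ has a holomorphic connection, which is absurd since its degree on $C$ is $3-g$.

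\subsection*{Second case: $2B-K=A+p$, with $|A|$ a trigonal pencil}
We write $s_D$ for the canonical section of an effective divisor $D$, and choose $n_1=s_ps_Z$. Then $\deg Z=g$, $K+A=B+Z$, and $\Xi=\zeta s_p\cdot H^0(A)$. Since $\zeta n_1=0$, Lemma \ref{span} gives $H^0(K-Z)=0$.

Hence $\pi_*(K-Z)\cong\O(-1)^2\oplus\O(-2)$. The trace is surjective on this sheaf, with kernel $s_ZN\otimes\O(-1)$, and the quotient of $E$ by this kernel is $\pi_*(K|_Z)$. As $h^0(Z)=1$, $Z$ contains no fibre, so this quotient is cyclic. Thus $\pi$ embeds $Z$ in $\P^1$, say as the zero scheme of a monic polynomial $T(s)$ of degree $g$. Moreover there are $k,b\in\O_Z=\C[s]/T$, without common zero, such that $V$ consists of the forms
\[\beta=s_Z\,\frac{Pn_2+P'n_1}{T}\,,\qquad\deg P,\deg P'<g,\qquad(P,P')\equiv U\cdot(k,b)\pmod T .\]
The map $\beta\mapsto U\in\O_Z$ is the isomorphism $V\to H^0(K|_Z)$.

At a point of $Z$ where $\pi$ is unramified, $k$ is a unit. A ramified point $x_0$ of $Z$ is simple in $Z$, and satisfies $k(x_0)=0$. Since $s_Zn_1/T$ is then regular along its fibre and nonzero at $x_0$, this fibre is $2x_0+p$. So there is at most one such point.

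Choose an unramified point $x\in Z$, taking $x=p$ if possible, and put $l=s-s(x)$. Adding a multiple of $n_1$ to $n_2$, we may assume $b(x)=0$. Then $\alpha=s_Zn_2/l$ lies in $V$ and is killed by $\xi=\zeta s_pl$. Its divisor is $D+D'$, with $D=Z-x$ and $D'\leq\dv n_2$.

Represent $\zeta$ by a form $\mu_0$ pulled back by $y=n_1/n_2$. Then $\db F_\alpha=\mu_0n_1n_2$, so $F_\alpha$ is a function of $y$. It takes different values at $y=0$ and $y=\infty$, because $\mu_0$ is not exact on $\P^1$. By \eqref{square}, $F_\alpha=\kappa$ on $D$ and $F_\alpha=-\kappa$ on $D'$, with $\kappa\neq0$. So Lemma \ref{residue} applies.

Write $b=lb_1$ with $b_1\in\O_D$. Let $j=\dim b_1\O_D$, and let $T_1=\gcd(b,T)$, which has degree $g-j$. The section $s_Zn_2/T_1$ is regular, so $n_2$ vanishes over $T_1=0$ on the two sheets which do not carry $Z$. Thus $2(g-j)\leq g+1$, and since $g\geq6$,
\begin{equation}\label{j}
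j\geq3 .
\end{equation}

Let $\beta\in V$ with $\deg P\leq g-2$; these forms are parameterized by $U\in\O_D$. Put $f=\beta/\alpha=l(P+yP')/T$, and let $\lambda(U)=\Res(b_1U\,l\,ds/T)$ be the coefficient of $s^{g-1}$ in $P'$. The pair $(sP,sP'-\lambda T)$ defines a form $\gamma\in V$ with $\gamma/\alpha=sf-\lambda ly$. Lemma \ref{residue} gives
\begin{equation}\label{hankel}
\Res_Df^2ds=2\lambda(U)\lambda'(U),\qquad\text{where }\lambda'(U)=\Res_Df\,d(ly).
\end{equation}

Let us compute the left-hand side. The residues of $(lP/T)^2ds$ at the unramified points of $Z$ add up to zero, by the residue theorem on $\P^1$. At these points $y/T$ is a unit times $s_p$, so only the cross term of $f^2$ remains. At a ramified point $x_0$ the residue is a multiple of $U(x_0)^2$, nonzero unless $x_0=p$. Therefore
\[\Res_Df^2ds=\Res(\theta U^2\,l\,ds/T),\qquad\text{where }\theta\in\O_D\text{ is a unit times }l^2s_pb_1 .\]
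The radical of this quadratic form is the annihilator of $\theta$. By \eqref{j} we have $\lambda\neq0$. If also $\lambda'\neq0$, then by \eqref{hankel} this annihilator is an ideal of colength $\leq2$ killed by $\lambda$, hence by $b_1$; this contradicts \eqref{j}. So $\lambda'=0$ and $\theta=0$.

A point $x'\neq x,p$ of $D$ would contribute to $\lambda'$ a nonzero multiple of $U(x')$, so $Z$ is supported on $\{x,p\}$. From $l^2s_pb_1=0$ and \eqref{j} we get $j=3$ and $2x+p\leq D$. By the choice of $x$, either $p=x$, or $p$ is ramified and simple in $Z$. In both cases $T_1=l^{g-3}$, so $\alpha$ is divisible by $l$.

Finally, restrict the family to a disc tangent to $\xi$. The relation $2Z+p\sim\dv\alpha+\dv l$ extends to this disc, with $Z$ and $p$ supported on holomorphic sections. By Abel's theorem, the sums of $\hat\alpha_t$ over the two sides differ by a period of $\alpha_t$. The derivative of this period at $0$ vanishes, since $\alpha'=dF_\alpha$. The motion of the points does not contribute to first order, because $\alpha$ vanishes at $x$ and $p$, and on $\dv\alpha$ and $\dv l$ with their multiplicities. So the sums of $F_\alpha$ over the two sides are equal:
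\[(2g+1)\kappa=0+(\kappa-2\kappa).\]
This contradicts $\kappa\neq0$, and the Theorem is proved.\qed

\begin{thebibliography}{ACGH}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris: \textsl{Geometry of algebraic curves I}. Grundlehren \textbf{267}, Springer (1985).

\bibitem[B]{B} A. Beauville: \textsl{A non-hyperelliptic curve with torsion Ceresa class}. arXiv:2105.07160.

\bibitem[BS]{BS} A. Beauville, C. Schoen: \textsl{A non-hyperelliptic curve with torsion Ceresa cycle modulo algebraic equivalence}. arXiv:2106.08390.

\bibitem[BLLS]{BLLS} D. Bisogno, W. Li, D. Litt, P. Srinivasan: \textsl{Group-theoretic Johnson classes and a non-hyperelliptic curve with torsion Ceresa class}. arXiv:2004.06146.

\bibitem[C]{C} G. Ceresa: \textsl{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}. Ann. of Math. \textbf{117} (1983), 285--291.

\bibitem[CP]{CP} A. Collino, G.P. Pirola: \textsl{The Griffiths infinitesimal invariant for a curve in its Jacobian}. Duke Math. J. \textbf{78} (1995), 59--88.

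\bibitem[D]{D} H. Deng: \textsl{A two-parameter family of genus three curves with generic Hodge group and torsion Ceresa normal function}. arXiv:2612.39498.

\bibitem[GZ]{GZ} Z. Gao, S.-W. Zhang: \textsl{Heights and periods of algebraic cycles in families}. Preprint (2024).

\bibitem[Ha]{Ha} R. Hain: \textsl{The rank of the normal functions of the Ceresa and Gross-Schoen cycles}. Forum Math. Sigma \textbf{13} (2025), e141.

\bibitem[H]{H} B. Harris: \textsl{Harmonic volumes}. Acta Math. \textbf{150} (1983), 91--123.

\bibitem[KT]{KT} M. Kerr, S. Tayou: \textsl{On the torsion locus of the Ceresa normal function}. arXiv:2406.19366.

\bibitem[LS]{LS} J. Laga, A. Shnidman: \textsl{Vanishing criteria for Ceresa cycles}. arXiv:2406.03891.

\bibitem[L]{L} R. Laterveer: \textsl{On the tautological ring of Humbert curves}. Manuscripta Math. \textbf{172} (2023).

\bibitem[PR]{PR} K. Paranjape, S. Ramanan: \textsl{On the canonical ring of a curve}. Algebraic geometry and commutative algebra II, 503--516, Kinokuniya (1988).

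\bibitem[PZ]{PZ} G.P. Pirola, F. Zucconi: \textsl{Variations of the Albanese morphisms}. J. Algebraic Geom. \textbf{12} (2003), 535--572.

\bibitem[QZ]{QZ} C. Qiu, W. Zhang: \textsl{Vanishing results in Chow groups for the modified diagonal cycles}. arXiv:2209.09736.
\end{thebibliography}

\end{document}
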